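\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm, amssymb}

\title[{\sf GJMS} spectra and Wodzicki's residue]
{Isospectral compactness and an exact Polyakov formula for {\sf GJMS} operators
using Wodzicki's residue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Na}{\nabla}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{trace}
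\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\lot}{lot}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Wres}{Wres}
\DeclareMathOperator{\wres}{wres}

\begin{document}

\begin{abstract}
On a closed manifold of even dimension $n\geq 6$, the metrics in a conformal class whose
{\sf GJMS} operators $P_2,\dots,P_n$ have prescribed spectra form a $C^\infty$-compact set.
On the sphere this holds modulo M\"obius maps, and in a flat class two more operators are used.
No curvature bound is assumed. The proof rests on an exact Polyakov formula in every even
dimension: the conformal anomaly of an explicit product of powers of the determinants
$\det P_{2k}$ is a $Q$-curvature, with no further local terms. The operator governing this
$Q$-curvature is given by the Wodzicki residue of a product of two commutators. The round metric
extremizes the product of determinants on every even dimensional sphere.
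\par
\noindent Math.Subj.Clas.: 53C18, 58J42, 58J52, 58J53.
Keywords: Wodzicki's residue, GJMS operators, $Q$-curvature, isospectral metrics.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Ug} Ugalde, extending a four dimensional computation of Connes \cite{Con}, obtains from
the residue $\Wres([F,f_1][F,f_2])$ a conformally invariant operator of order $n$ on any closed
manifold of even dimension $n$. Here $F$ is the sign operator on middle dimension forms. The
motivation is Polyakov's formula \cite{Pol}: for metrics $g$ and $g_w=e^{2w}g$ of equal area on
a surface,
$$
\log\frac{\det\Delta_{g_w}}{\det\Delta_g}=-\frac1{12\pi}\int_M(w\Delta w+2Kw)\,dv .
$$
From this formula Osgood, Phillips and Sarnak \cite{OPS} derived two theorems. Metrics of constant
curvature extremize the determinant, and isospectral sets of metrics are compact.

The right hand side has an analogue in every even dimension. The {\sf GJMS} operators
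\cite{GJMS} are natural, formally selfadjoint operators $P_{2k}=\Delta^k+\lot$, defined for
$1\leq k\leq n/2$, such that
$$
P_{2k}^{g_w}=e^{-(n/2+k)w}P_{2k}\,e^{(n/2-k)w}.
$$
Branson's $Q$-curvature \cite{Br1} satisfies $e^{nw}Q^{g_w}=Q+P_nw$, so the analogue is
$\int(wP_nw+2Qw)\,dv$. The difficulty lies on the left hand side. The determinant of the conformal
Laplacian, or of the Paneitz operator, contains further terms which are nonlinear in $w$
\cite{BO,Br1,Br2}, and their number grows quickly with $n$. They were controlled on $S^4$ in
\cite{BCY} and on $S^6$ in \cite{Br1}, giving extremal theorems there.

Isospectral compactness in a conformal class was proved in dimension three by
Brooks--Perry--Yang \cite{BPY} and Chang--Yang \cite{CY1}. In dimension four, Branson--Chang--Yang
\cite{BCY} bound the conformal factor in $H^2$ over Einstein, locally symmetric backgrounds; for
the Laplacian see also \cite{LW,Xu}. In higher dimensions, the results we know assume a curvature
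bound, for instance in $L^p$ with $p>n/2$ \cite{Gu}.

We extend both theorems, within a conformal class, to all even dimensions by using the {\sf GJMS}
operators together. Write $n=2m$ and let $U_k$ be the constant term in the heat kernel expansion of
$P_{2k}$. Put
$$
b_k=\frac{2(-1)^{k-1}(m!)^2}{k^2(m-k)!\,(m+k)!},\qquad
c_n=\frac{2(-1)^{m-1}(m-1)!}{3(4\pi)^m\,n!},
$$
$$
\cQ=\frac1{c_n}\sum_{k=1}^m b_kU_k,\qquad
\log\cD(g)=\sum_{k=1}^m\frac{b_k}{k}\log\det P_{2k}.
$$
Zero modes enter through $G_k(w)=\det\bigl(\int_M e^{2kw}\varphi_a\varphi_b\,dv\bigr)$, where
$\{\varphi_a\}$ is an orthonormal basis of $\ker P_{2k}$. If the kernel is trivial, $G_k=1$.

\begin{theorem}
\label{thmQ}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n=2m$.
\begin{itemize}
\item[i.] $e^{nw}\cQ^{g_w}=\cQ+\cP w$, where $\cP=\Delta^m+\lot$ is a natural, formally selfadjoint
differential operator with $\cP1=0$ and $\cP^{g_w}=e^{-nw}\cP$.
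\item[ii.] There is a scalar pseudo-differential operator $S=\log\Delta+\lot$ with
$$
\Wres([S,f_1][S,f_2])=-12\,c_n\int_M f_1\,\cP f_2\,dv .
$$
\item[iii.] If $g$ is locally conformally flat, then $\cP=P_n$ and $\cQ=Q$.
\item[iv.] For every $w\in C^\infty(M)$,
$$
\log\frac{\cD(g_w)}{\cD(g)}=-c_n\int_M(w\cP w+2\cQ w)\,dv+\sum_{k=1}^m\frac{b_k}{k}\log G_k(w).
$$
\item[v.] Among the conformal metrics of standard volume on the round $S^n$, the functional
$(-1)^m\log\cD$ is minimized exactly by the M\"obius images of the round metric.
\end{itemize}
\end{theorem}

For $n=2$, (iv) is Polyakov's formula. For $n=4$ we have $\cD^{24}=(\det P_2)^{32}/\det P_4$, and the
cancellation can be checked against the explicit formulas of \cite{BO,Br2}.

Call two metrics \emph{{\sf GJMS}-isospectral} if, for each $k\leq n/2$, their operators $P_{2k}$
have the same eigenvalues with the same multiplicities. Our main result is the following.

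\begin{theorem}
\label{thmC}
Let $M$ be a closed connected manifold of even dimension $n\geq4$. Consider a conformal class on $M$
which contains no flat metric and, if $n=4$, no scalar flat metric. Let $\cI$ be the set of metrics
in the class which are {\sf GJMS}-isospectral to a given one.
\begin{itemize}
\item[i.] If the class is not that of the round sphere, $\cI$ is compact in the $C^\infty$ topology.
\item[ii.] On the round sphere, $\cI$ is compact modulo M\"obius transformations.
\end{itemize}
\end{theorem}

Flat classes carry {\sf GJMS} operators of all orders. They are covered by
Proposition~\ref{propflat}, which also uses $P_{n+2}$ and $P_{n+4}$. Our arguments need all $n/2$
spectra. They do not settle the compactness problem or the extremal problem for a single operator.

Section~\ref{secnot} fixes notation and lists the results we quote. In Section~\ref{secrec} we show
that the symbol of $k^{-1}\log P_{2k}$ is an even polynomial in $k$ of controlled degree.
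Theorem~\ref{thmQ} follows in Section~\ref{secQ}. Section~\ref{secbound} bounds isospectral conformal
factors in $H^m$, Section~\ref{seccrit} shows that they are precompact in $H^m$, and
Section~\ref{secproof} completes the proof of Theorem~\ref{thmC}.

\section{Notations and conventions}
\label{secnot}

We write $\Delta=\delta d$, and $\Sc$, $\Rc$, $W$ for the scalar, Ricci and Weyl curvatures. Norms,
derivatives and $dv$ refer to a background metric $g$. We abbreviate $P_{2k}^{g_w}$, $U_k^{g_w}$ and
$dv_{g_w}$ to $P_{2k}^w$, $U_k^w$ and $dv_w$. Multiplication by $e^{mw}$ is a unitary equivalence
between $P^w_{2k}$ and
$$
A_k(w)=e^{-kw}P_{2k}\,e^{-kw}\quad\text{on }L^2(dv).
$$

The residue density of an operator $B$ with symbol $\sum\sigma_j$ is
$$
\wres B=(2\pi)^{-n}\int_{|\xi|=1}\sigma_{-n}(x,\xi)\,d\xi\,dx,
$$
with $d\xi$ the usual surface measure, and $\Wres B=\int_M\wres B$. The heat kernel has an expansion
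$e^{-tP_{2k}}(x,x)\sim\sum_jt^{(j-m)/k}a_j(P_{2k})$ with natural coefficients, and $U_k=a_m(P_{2k})$.
By \cite{Wo,Sc},
\begin{equation}
\label{resheat}
\wres P_{2k}^{(j-m)/k}=\frac{2k\,a_j(P_{2k})\,dv}{\Gamma((m-j)/k)},\qquad
U_k\,dv=-\frac1{2k}\wres\log P_{2k}.
\end{equation}

Let $\zeta_k(s)=\sum_{\lambda\neq0}|\lambda|^{-s}$ over the spectrum of $P_{2k}$, and
$\log\det P_{2k}=-\zeta_k'(0)$. By the conformal variation formula of Branson and \O rsted
\cite{BO,Br1}, $\kappa_k=\int U_k\,dv$ is a conformal invariant and
\begin{equation}
\label{BOformula}
\log\frac{\det P^w_{2k}}{\det P_{2k}}=-2kF_k(w)+\log G_k(w),\quad
F_k(w)=\int_0^1\!\!\int_M w\,U_k^{tw}\,dv_{tw}\,dt .
\end{equation}
Here the projection $\Pi$ on $\ker A_k(tw)$ contributes through
$\partial_t\log G_k(tw)=2k\Tr(w\Pi)$.

Let $\fl$ be the Lie algebra of operators $X=a\log\Delta+f+B$, taken modulo smoothing operators, with
$a\in\mathbb R$, $f$ a real smooth function and $B$ classical of order $-1$. The equation
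$\partial_te^{tX}=Xe^{tX}$ can be solved one homogeneous component at a time. This gives a bijection
$X\mapsto e^X$ from $\fl$ onto the group of classical symbols with principal part of the form
$e^f|\xi|^{2a}$. As all symbols are scalar, a Lie monomial of length $q\geq2$ in $\fl$ is classical of
order at most $1-q$. So the Campbell--Hausdorff series is finite in each homogeneity, and it computes
$\log(e^Xe^Y)$. The density $\wres X$ is well defined, and
\begin{equation}
\label{trace}
\Wres[X,B]=0\qquad(X\in\fl,\ B\text{ classical}).
\end{equation}
For these facts see \cite{KV,Ok}. Since $f_0[f,B]=[f,f_0B]$ for functions $f_0,f$, it follows that
$\wres[f,B]=0$ pointwise.

We also use the canonical trace density $t(B)$ of \cite{KV}. If $B(\ga)$ is a holomorphic family of
order $-2\ga$, then $t(B(\ga))$ is the meromorphic continuation of the diagonal of its kernel. Its
poles are simple, with residue $\frac12\wres B(\ga)$.

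Finally, for $|p|<1$ the mean of $|\xi+p|^{-2a}$ over the unit sphere in $\mathbb R^n$ is
\begin{equation}
\label{mean}
\sum_{j\geq0}\frac{(a)_j\,(a-m+1)_j}{j!\,(m)_j}\,|p|^{2j},\qquad (a)_j=a(a+1)\cdots(a+j-1).
\end{equation}

\subsection{Why $k=0$?}

If $k$ could be small, the Campbell--Hausdorff formula would give
$$
k^{-1}\log A_k(w)=k^{-1}\log P_{2k}-2w+k^2(\text{double commutators})+O(k^4).
$$
The residue density of the double commutators turns out to be linear in $w$. So the coefficient of
$k^2$ in $U_k$ should be a $Q$-curvature. We will see that $U_k$ is an even polynomial in $k$ of
degree at most $n$. The $m$ available operators are then just enough to recover that coefficient, up
to a conformal invariant. For the round sphere, the polynomial dependence on $k$ is visible in the
formulas of D\'\i az \cite{Di} and Dowker \cite{Do}.

\section{A recursive approach to the symbol of $\log P_{2k}$}
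\label{secrec}

Let $g_+=r^{-2}(dr^2+g_r)$, where $g_r$ is the even Fefferman--Graham expansion of $g$ through order
$r^n$. The undetermined trace free part of the last coefficient is chosen arbitrarily. Let
$\vartheta=dv_{g_r}/dv$. Then
$$
r^{-m}\vartheta^{1/2}(\Delta_{g_+}-m^2)\,r^m\vartheta^{-1/2}
\sim-(r\partial_r)^2+r^2\sum_{i\geq0}r^{2i}H_i ,
$$
where the $H_i$ are differential operators on $M$ of order at most $2$, and $H_0-\Delta$ has order
$0$. For $k\leq m$, the operator $P_{2k}$ is, up to a constant, the obstruction to solving
$\Delta_{g_+}u=(m^2-k^2)u$ with $u=r^{m-k}(f_0+O(r^2))$ in formal power series \cite[\S4]{GZ}.

Put $\mu_j=4j(j-k)$. For $r^{-m}\vartheta^{1/2}u=\sum f_jr^{2j-k}$ the equation reads
$\mu_jf_j=\sum_iH_if_{j-1-i}$. Comparing principal symbols, we get $P_{2k}=D_k$, where
\begin{equation}
\label{recD}
D_0=1,\qquad D_j=\sum_{i=0}^{j-1}\mu_{j-1}\cdots\mu_{j-i}\,H_iD_{j-1-i}.
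\end{equation}
This is the recursion behind the proof of Juhl's formulae in \cite{FG}. We use it to write $P_{2k}$
as a product of $k$ pseudo-differential operators of order two.

\subsection{A filtration by degree}

\begin{definition}
A family of classical symbols of fixed order $d$, depending on real parameters, is \emph{admissible}
if for each $l\geq0$ its component of homogeneity $d-l$ is a polynomial of degree at most $l$ in the
parameters. For families in $\fl$ we take $d=0$ and count the logarithmic term in the component $l=0$.
\end{definition}

By the composition formula, the $l$-th component of a product is a sum of terms
$\partial_\xi^\alpha\sigma\cdot D_x^\alpha\sigma'$. Here $\sigma$ and $\sigma'$ are the $l_1$-th and
$l_2$-th components of the factors, and $l_1+l_2+|\alpha|=l$. By induction on $l$, admissibility is
therefore preserved by products, inverses, $\exp$ and $\log$. It is also preserved by translating the
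parameters. In a commutator the terms with $\alpha=0$ cancel. Hence:
\begin{itemize}
\item[($*$)] in a Lie monomial of length $q$ in admissible families of $\fl$, the component of
homogeneity $-l$ has degree at most $l-q+1$.
\end{itemize}

\begin{proposition}
\label{propLambda}
There is an admissible family $\La(\ga)\in\fl$, even in $\ga$ and with leading part $\log\Delta$, such
that $P_{2k}=e^{k\La(k)}$ for $1\leq k\leq m$. If $g$ is flat, we may take $\La(\ga)=\log\Delta$.
\end{proposition}

\begin{proof}
For real $j$ and $k$, define $T(j)=T(j,k)$ by
\begin{equation}
\label{recT}
T(j)=H_0+\sum_{i\geq1}\mu_{j-1}\cdots\mu_{j-i}\,H_i\,T(j-i)^{-1}\cdots T(j-1)^{-1}.
\end{equation}
The $i$-th summand has order $2-2i$, and its numerical factor has degree $2i$ in $(j,k)$. So
\eqref{recT} determines the components of $T$ successively, and $T$ is admissible of order $2$.
Because $\mu_0=0$, induction in \eqref{recD} gives $D_j=T(j)\cdots T(1)$.

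Let $X(j,k)=\log T(j,k)$, and $Z(p,k)=\log\bigl(T(p,k)\cdots T(1,k)\bigr)$ for integers $p\geq0$.
The Campbell--Hausdorff formula gives
$$
Z(p,k)=\sum_{q\geq1}\sum_{s=1}^q\ \sum_{p\geq j_1>\dots>j_s\geq1}
C_{q,s}\bigl(X(j_1,k),\dots,X(j_s,k)\bigr),
$$
where $C_{q,s}$ is the part of $\log(e^{Y_1}\cdots e^{Y_s})$ that has length $q$ and involves all $s$
letters. The innermost sum turns a polynomial of degree $d$ in $(j_1,\dots,j_s,k)$ into one of degree
at most $d+s$ in $(p,k)$, vanishing at $p=0$. By ($*$), the component of $Z$ of homogeneity $-l$ is a
polynomial of degree at most $l+1$ divisible by $p$. So $Z$ extends to real $p$, and
$\La(\ga)=Z(\ga,\ga)/\ga$ is admissible.

The identity $Z(p,k)=\log(e^{X(p,k)}e^{Z(p-1,k)})$ is polynomial in each homogeneity. It holds for
positive integers $p$, hence for all $p$. So for a positive integer $k$,
$$
1=e^{Z(0,-k)}=T(0,-k)\cdots T(1-k,-k)\,e^{Z(-k,-k)}.
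$$
Now $\mu_j(-k)=\mu_{j+k}(k)$, so uniqueness in \eqref{recT} gives $T(j,-k)=T(j+k,k)$. Therefore
$Z(-k,-k)=-Z(k,k)$, and $\La$ is even. If $g$ is flat, we take $g_r=g$ and get $T=\Delta$.
\end{proof}

For $w\in C^\infty(M)$ define $\La_w(\ga)$ by
\begin{equation}
\label{defLw}
e^{\ga\La_w(\ga)}=e^{-\ga w}\,e^{\ga\La(\ga)}\,e^{-\ga w}.
\end{equation}
Thus $A_k(w)=e^{k\La_w(k)}$ for $k\leq m$. The series $\log(e^Xe^Ye^X)$ contains only monomials of odd
length, and it gives
\begin{equation}
\label{CH}
\La_w=\La-2w-\frac{\ga^2}6\Bigl([\La,[\La,w]]+[w,[w,\La]]\Bigr)+\sum_{q\geq2}\ga^{2q}Z_{2q+1}(w,\La).
\end{equation}
Here $\La=\La(\ga)$, and $Z_{2q+1}$ is a Lie polynomial of length $2q+1$. By ($*$), \emph{the family
$\La_w(\ga)$ is again admissible and even}.

\section{$\cQ$ and the Wodzicki residue}
\label{secQ}

\begin{proof}[Proof of Theorem~\ref{thmQ}]
Let $S=\La(0)$. By admissibility and evenness there are densities $\alpha_i(w)$ with
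$$
-\tfrac12\wres\La_w(\ga)=\sum_{i=0}^m\alpha_i(w)\,\ga^{2i}.
$$
By \eqref{resheat}, the value at $\ga=k\leq m$ is $U^w_k\,dv_w$. Since $\wres[w,B]=0$, formula
\eqref{CH} gives
$$
\alpha_0(w)=\alpha_0(0),\qquad\alpha_1(w)=\alpha_1(0)+\tfrac1{12}\wres[S,[S,w]].
$$
The numbers $k^2b_k=\prod_{i\neq k}i^2/(i^2-k^2)$ are the Lagrange weights which recover the value at
$0$ of a polynomial of degree $m-1$ from its values at $1^2,\dots,m^2$. Hence
$$
c_n\cQ^{g_w}dv_w=\alpha_1(w)+\Bigl(\sum_k b_k\Bigr)\alpha_0(w)
=c_n\cQ\,dv+\tfrac1{12}\wres[S,[S,w]].
$$
This is the transformation law in (i), with $12c_n\,\cP w\,dv=\wres[S,[S,w]]$. The operator $\cP$ is
the conformal variation of the natural density $\cQ\,dv$, so it is a natural differential operator.
Applying the law twice gives its covariance. By \eqref{trace},
$$
\Wres(f_1[S,[S,f_2]])=-\Wres([S,f_1][S,f_2]).
$$
This proves (ii) and selfadjointness. Clearly $\cP1=0$.

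For a flat metric and $w=e^{ip\cdot x}$, the symbol of $[S,[S,w]]$ is
$w\,(\log|\xi+p|^2-\log|\xi|^2)^2$. We differentiate the term $j=m$ of \eqref{mean} twice at $a=0$,
using
$$
(a)_m(a-m+1)_m=a^2\prod_{i=1}^{m-1}(a^2-i^2),\qquad m!\,(m)_m=n!/2 .
$$
This gives
$$
\wres[S,[S,w]]=\frac{|S^{n-1}|}{(2\pi)^n}\cdot\frac{4(-1)^{m-1}((m-1)!)^2}{n!}\,|p|^nw\,dx
=12c_n|p|^nw\,dx .
$$
So flat metrics have $\cP=\Delta^m$ and $\cQ=0$. By naturality $\cP=\Delta^m+\lot$ in general, which
completes (i), and the transformation laws give (iii).

From (i),
\begin{equation}
\label{sumF}
\sum_{k=1}^mb_kF_k(w)=\frac{c_n}2\int_M(w\cP w+2\cQ w)\,dv ,
\end{equation}
so (iv) follows from \eqref{BOformula}.

On the round sphere $P_{2k}$ is invertible for $k<m$, and $\ker P_n$ consists of the constants. So
every $G_k(w)$ equals $1$ when $g_w$ has the standard volume. With $d\sigma$ the normalized measure,
Beckner's inequality \cite{Be} states that
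$$
\frac1{2(n-1)!}\int wP_nw\,d\sigma+\int w\,d\sigma\geq\frac1n\log\int e^{nw}\,d\sigma ,
$$
with equality exactly when $g_w$ is a multiple of a M\"obius image of $g$. Since $Q=(n-1)!$, this
proves (v).
\end{proof}

\section{A bound for the conformal factors}
\label{secbound}

From now on $n\geq 4$, $M$ is connected, and we regard $\cI$ as a set of conformal factors $w$. The
background metric $g$ may be chosen freely in the class. The volume $\int e^{nw}dv$ is a heat
invariant, so it is constant on $\cI$.

\begin{lemma}
\label{lemF}
$F_k$ extends to a continuous polynomial of degree $n$ on $H^m(M)$. Its part of degree $n$ is
$\beta_k\int|\Na w|^n\,dv$, with $\beta_k\neq0$.
\end{lemma}

\begin{proof}
We have $F_k(w)=-\frac12\int_0^1\int_Mw\wres\La_{tw}(k)\,dt$. Each commutator in \eqref{CH} is a
combination of terms $[w,Y]$ and $[\La,Y]$, with $Y$ a Lie monomial of length at least $2$. By
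\eqref{trace},
$$
\Wres(w[w,Y])=0,\qquad\Wres(w[\La,Y])=-\Wres([\La,w]Y).
$$
So $F_k(w)-\int wU_k\,dv$ is the integral of a polynomial in the $\Na^aw$, $a\geq1$. Each monomial has
at least two factors and at most $n$ derivatives in all. After integration by parts no factor has
more than $m$ derivatives. Since $\|\Na^aw\|_{L^{n/a}}\leq C\|w\|_{H^m}$ for $1\leq a\leq m$,
H\"older's inequality gives continuity.

Only monomials of length at most $n+1$ in \eqref{CH} have a residue, and those containing $\La$ once
contribute nothing. So the part of degree $n$ comes from $Z'$, the part of $Z=\log(e^Xe^Ye^X)$ of
degree $n-1$ in $X$ and $2$ in $Y$. Now $Z'$ is a combination of brackets $[\ad_X^aY,\ad_X^bY]$ with
$a+b=n-1$. For an invariant pairing it follows that
$$
\langle X,Z'\rangle=\beta\,\langle\ad_X^mY,\ad_X^mY\rangle
$$
with a universal number $\beta$. This applies both to the residue pairing and to the trace pairing of
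matrices. Take $X=\frac x2\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and
$Y=y\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. The eigenvalues $\pm z$ of $Z$ satisfy
$\cosh z=\cosh x\cosh y$, so
$$
\tr(XZ)=\tfrac14\,x\partial_x\tr Z^2=\tfrac12\,x\partial_x\bigl(x^2+y^2x\coth x\bigr)+O(y^4).
$$
No even Taylor coefficient of $x\coth x$ vanishes, hence $\beta\neq0$. Finally, $(\ad_w^m\La)^2$ has
order $-n$ and principal symbol $(-1)^m\bigl((dw\cdot\partial_\xi)^m\log|\xi|^2\bigr)^2$. Its residue
is a nonzero multiple of $\int|\Na w|^n\,dv$.
\end{proof}

\subsection{The volume does not concentrate}

We want to know that
\begin{equation}
\label{NC}
\inf_{w\in\cI}\int_Me^{pw}\,dv>0\quad\text{for some }0<p<n.
\end{equation}
When the Weyl tensor is of no help, we use the mass. For its relation to the local zeta function,
compare \cite{Lu}.

\begin{lemma}
\label{lemmass}
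Suppose that $P_2>0$, that the class is not that of the round sphere, and that either $n=4$ or $g$ is
locally conformally flat. Then there is a positive smooth density $\mathfrak m$ such that
$\int e^{2w}\mathfrak m$ is constant on $\cI$.
\end{lemma}

\begin{proof}
Call $w$ \emph{adapted} to $x$ if $g_w$ is flat near $x$ or, for $n=4$, if $g_w$ gives conformal normal
coordinates at $x$. In that case every $a_{m-1}(P^w_{2k})$ vanishes at $x$; for $n=4$ these are
multiples of the scalar curvature. Since $\wres A_1(w)^{-1}=e^{2w}\wres P_2^{-1}$, it follows from
\eqref{resheat} that this density vanishes identically, for every $w$.

For $\ga$ near $1$, choose a holomorphic family $B(\ga)$ with symbol $e^{-\ga\La(\ga)}$ and with
$B(1)=P_2^{-1}$. Then $t(B(\ga))$ is regular at $\ga=1$. Let $\mathfrak m$ be its value there, and let
$z_w$ be the value of $t(A_1(w)^{-\ga})$. The family
$$
\frac{e^{\ga w}B(\ga)e^{\ga w}-A_1(w)^{-\ga}}{\ga-1}
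$$
is holomorphic of order $-2\ga$. By \eqref{defLw}, its symbol at $\ga=1$ is
$\partial_\ga e^{-\La_w(\ga)}|_{\ga=1}$. Taking the residue of its trace density, we get
$$
e^{2w}\mathfrak m-z_w=\tfrac12\,\partial_\ga\big|_{\ga=1}\wres e^{-\La_w(\ga)} .
$$
The family $e^{-\La_w(\ga)}$ is admissible of order $-2$. So its residue density is an even polynomial
of degree at most $n-2$, and is determined by its values at $\ga=1,\dots,m$. By \eqref{resheat} there
are universal constants $d_k$ with
$$
e^{2w}\mathfrak m=z_w+\sum_{k=1}^md_k\,a_{m-1}(P^w_{2k})\,dv_w .
$$
The integral of $z_w$ is $\zeta_1(1)$ for the metric $g_w$. So the integral of the right hand side is
determined by the spectra.

Now let $w$ be adapted to $x$, so that $e^{2w}\mathfrak m=z_w$ at $x$. The Green function of $P_2^w$
with pole $x$ is $c\,d(x,\cdot)^{2-n}+\mu+o(1)$. Writing it as the time integral of the heat kernel
shows that $z_w=\mu\,dv_w$ at $x$. Under our hypotheses the positive mass theorem states that $\mu>0$;
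see \cite{LP} for $n=4$ and \cite{SY} for the locally conformally flat case.
\end{proof}

\begin{lemma}
\label{lemNC}
Condition \eqref{NC} holds in the situation of Theorem~\ref{thmC}(i).
\end{lemma}

\begin{proof}
(a) Suppose $\langle P_{2k}f,f\rangle<0$ for some smooth $f$ and some $k<m$. The lowest eigenvalue of
$P^w_{2k}$ is at most $\langle P_{2k}f,f\rangle/\int e^{2kw}f^2\,dv$. This gives \eqref{NC} with $p=2k$.

(b) Suppose $n\geq6$ and $W\not\equiv0$. We have $\wres A_{m-2}(w)^{-1}=e^{(n-4)w}\wres P_{n-4}^{-1}$.
So $a_2(P_{n-4})$ is a pointwise conformal invariant of weight $-4$, hence a multiple of $|W|^2$
(compare \cite{Po}). The multiple is not zero, because Ricci flat metrics have $P_{n-4}=\Delta^{m-2}$
and $a_2(\Delta)=(4\pi)^{-m}|W|^2/180$. Thus $\int e^{(n-4)w}|W|^2\,dv$ is a positive constant on
$\cI$, and \eqref{NC} holds with $p=n-4$.

(c) Otherwise $n=4$ or $W\equiv0$. If the lowest eigenvalue of $P_2$ is negative, use (a). If it is
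positive, use Lemma~\ref{lemmass}. If it is zero, we may take $g$ scalar flat. By hypothesis $n\geq6$
and $g$ is not flat, so $\Rc\not\equiv0$. Then
$\langle P_41,1\rangle=-\frac{n-4}{(n-2)^2}\int|\Rc|^2\,dv<0$, and (a) applies.
\end{proof}

\subsection{The bound in $H^m$}

\begin{proposition}
\label{propbound}
If \eqref{NC} holds, then $\cI$ is bounded in $H^m$. On the round sphere, the set of $w\in\cI$ for
which $e^{nw}dv$ has center of mass zero is bounded in $H^m$.
\end{proposition}

\begin{proof}
Assume \eqref{NC}. As the volume is fixed, H\"older's and Chebyshev's inequalities show that each
$w\in\cI$ satisfies $|w|\leq C$ on a set of measure at least $1/C$. By Poincar\'e's inequality,
\begin{equation}
\label{poinc}
\|w\|_{L^2}\leq C(1+\|\Na w\|_{L^2}).
\end{equation}
For a unit vector $\varphi\in\ker P_{2k}$, Jensen's inequality and the volume bound give
$$
\exp\Bigl(2k\int w\varphi^2\,dv\Bigr)\leq\int e^{2kw}\varphi^2\,dv\leq C .
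$$
Hence $|\log G_k(w)|\leq C(1+\|w\|_{L^2})$. The determinants are constant on $\cI$, so by
\eqref{BOformula} the same bound holds for $|F_k(w)|$.

Put $T=\|w\|_{H^m}$. From \eqref{sumF}, G\aa rding's inequality and \eqref{poinc} we get
$T\leq C(1+\|\Na w\|_{L^n})$. Lemma~\ref{lemF} and the bound for $F_1$ give
$\|\Na w\|_{L^n}^n\leq C(1+T)^{n-1}$. So $T$ is bounded.

On the sphere, \eqref{BOformula} and \eqref{sumF} show that
$\frac1{2(n-1)!}\int wP_nw\,d\sigma+\int w\,d\sigma$ is constant on $\cI$. When the center of mass is
zero, there are constants $\theta<1$ and $C$ such that
$$
\frac1n\log\int e^{nw}\,d\sigma\leq\frac{\theta}{2(n-1)!}\int wP_nw\,d\sigma+\int w\,d\sigma+C ;
$$
see \cite{CY2,WX}. Subtracting, we bound $\int wP_nw\,d\sigma$ and then $\int w\,d\sigma$.
\end{proof}

\section{The functionals $F_k$ at critical regularity}
\label{seccrit}

The $H^m$ norm is scale invariant, so a bounded sequence may still lose energy at small scales. We now
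show that an isospectral sequence does not.

\begin{proposition}
\label{propstrong}
If $w_i\in\cI$ converges weakly in $H^m$ to $w$, then $F_k(w_i)\to F_k(w)$ for all $k\leq m$, and
$w_i\to w$ strongly in $H^m$.
\end{proposition}

Fix $k$, and write $P$, $A(w)$ and $F$ for $P_{2k}$, $A_k(w)$ and $F_k$. Let $N=4n+2$. Solve the
Vandermonde system $\sum_{i=0}^m\theta_i4^{i(j-m)}=\delta_{jm}$, $0\leq j\leq m$, and put
$$
\phi(\lambda)=\sum_{i=0}^m\theta_i(1+4^{ki}\lambda)^{-N},\qquad\psi(\lambda)=-2k\lambda\phi'(\lambda).
$$
The resolvent parametrix gives
$(1+h^{2k}P)^{-N}(x,x)\sim\sum_j\frac{\Gamma(N+(j-m)/k)}{\Gamma(N)}h^{2j-n}a_j(P)$ as $h\to0$. Therefore
\begin{equation}
\label{expand}
\phi(h^{2k}P)(x,x)=U_k(x)+O(h^2),\qquad\psi(h^{2k}P)(x,x)=O(h^2).
\end{equation}
These estimates are uniform over metrics with uniform bounds on the injectivity radius and on all
derivatives of the curvature. For smooth $w$ and small $h$, define the spectral invariant
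$$
\Theta(w,h)=\int_0^h\Bigl(\Tr\phi(s^{2k}A(w))-\kappa_k\Bigr)\frac{ds}s .
$$
The variation of the integrand in a direction $\dot w$ is
\begin{equation}
\label{var}
\Tr\bigl(\dot w\,\psi(s^{2k}A(w))\bigr)=-s\partial_s\Tr\bigl(\dot w\,\phi(s^{2k}A(w))\bigr).
\end{equation}

\begin{lemma}
\label{lemsoft}
On each ball in $H^m$, and for all sufficiently small $h$, the function $\Theta(\cdot,h)-F$ has a weakly
sequentially continuous extension.
\end{lemma}

\begin{proof}
By \eqref{var} and \eqref{expand},
$$
\Theta(w,h)-F(w)=\Theta(0,h)-\int_0^1\Tr\bigl(w\,\phi(h^{2k}A(tw))\bigr)\,dt .
$$
Put $\rho=e^{2ktw}$. The trace is a combination of terms $\Tr\bigl(\cR w\rho(\cR\rho)^{N-1}\bigr)$ with
$\cR=(4^{ki}h^{2k}P+\rho)^{-1}$. By the theorems of Trudinger and Rellich, $\rho^{\pm1}$ and $w\rho$ are
bounded in $L^n$ on the ball, and they converge in $L^n$ when $w$ converges weakly. We have
$$
\langle Pf,f\rangle\geq c\|f\|_{H^k}^2-C\|f\|_{L^1}^2,\qquad
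\|f\|_{L^1}^2\leq\int\rho^{-1}\int\rho|f|^2 .
$$
So for fixed small $h$, the maps $\cR:H^{-k}\to H^k$ are uniformly bounded. Multiplication by
$\eta\in L^n$ maps $H^{1/2}$ to $H^{-1/2}$. Since $N>n$, its Schatten $N$-norm as a map from $H^k$ to
$H^{-k}$ is at most $C\|\eta\|_{L^n}$. Thus the traces are bounded and depend continuously on
$(\rho,w\rho)\in L^n\times L^n$.
\end{proof}

\subsection{A local estimate}

Fix $x\in M$ and a small length $\ell$. In this subsection, norms, balls and kernels refer to the metric
$\tilde g=\ell^{-2}g$, whose {\sf GJMS} operator is $\tilde P=\ell^{2k}P$. Let $B_y$ be the unit ball
about $y$, and $\jy=1+\tilde d(x,y)$. A smooth function $V>0$ is \emph{$K$-tame} if
$$
\|V\|_{L^{2n}(B_y)}+\|V^{-1}\|_{L^1(B_y)}\leq K\jy^{1/2}\quad\text{for all }y.
$$
Define the number $\cK_V$ by $\psi(V^{-1/2}\tilde PV^{-1/2})(x,x)=V(x)\,\cK_V$.

\begin{lemma}
\label{lemlocal}
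Given $K$ and $L$, there are $\ell_0$ and $C$ such that, for $\ell\leq\ell_0$ and $K$-tame $V$ and $V'$,
$$
|\cK_V|\leq C,\qquad|\cK_V-\cK_{V'}|\leq C\sup_y\jy^{-L}|V(y)-V'(y)| .
$$
\end{lemma}

\begin{proof}
On each unit ball,
$$
\|f\|^2_{H^k(B_y)}\leq C\bigl(\|\Na^kf\|^2_{L^2(B_y)}+\|f\|^2_{L^1(B_y)}\bigr)
\leq C\jy^{1/2}\int_{B_y}\bigl(|\Na^kf|^2+V|f|^2\bigr).
$$
The rescaled G\aa rding inequality is
$\langle\tilde Pf,f\rangle\geq c\|\Na^kf\|^2-C\ell^{2k}\|f\|^2$, and $\jy\leq C/\ell$. So for small
$\ell$,
$$
\langle(4^{ki}\tilde P+V)f,f\rangle\geq c\int\jy^{-1/2}\sum_{a\leq k}|\Na^af|^2 .
$$
Conjugate the operator by a smooth weight comparable to $(R+\jy)^b$, with $b$ real. This changes the
form by at most $C_b\int(R+\jy)^{-1}\sum_{a\leq k}|\Na^af|^2$, which is absorbed when $R$ is large.
Hence $\cR=(4^{ki}\tilde P+V)^{-1}$ satisfies
$$
\|\jy^{b-1/4}\cR f\|_{L^2}\leq C_b\|\jy^{b+1/4}f\|_{L^2}\quad\text{for every }b.
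$$

Say that an operator has type $(p,p')$ if there is $c$ such that, for every $b$, it is uniformly bounded
from the norm $\sup_y\jy^{b+c}\|f\|_{L^p(B_y)}$ to the norm $\sup_y\jy^b\|f\|_{L^{p'}(B_y)}$. We have
shown that $\cR$ has type $(2,2)$. Multiplication by $V$ raises $1/p$ by $1/(2n)$, while interior
estimates for $\tilde P$ lower it by $1/n$. Iterating in the equation $4^{ki}\tilde P\cR f=f-V\cR f$
shows that $\cR$ has type $(p,p')$ if $p\geq2$ and $0\leq1/p-1/p'\leq1/n$. By duality and interpolation
the same holds for all $p\geq1$.

Consider functions $\Phi=\cR V\cR\cdots V\cR\,\delta_x$, in which any factor may be replaced by its
primed version. By the above, $\|\jy^b\Phi\|_{L^1}\leq C_b$ for all $b$. If $\Phi$ contains at least
$2n$ resolvents, then also $\|\jy^b\Phi\|_{L^\infty}\leq C_b$.

The number $\cK_V$ is a fixed combination of values $\Phi(x)$ with $N$ or $N+1$ resolvents. This gives
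the first bound. For the second, replace the factors one at a time, using $\cR-\cR'=-\cR(V-V')\cR'$. The
difference becomes a combination of integrals $\int\Phi_1(V-V')\Phi_2$. In each, $\Phi_1$ and $\Phi_2$
together contain at least $N$ resolvents, so one of them contains at least $2n$.
\end{proof}

\subsection{Summation over scales}

\begin{lemma}
\label{lemhard}
Let $w\in H^m$ and $u_r=\exp(-(r^2\Delta)^n)w$. There is $r_0>0$ such that
$\sup_{r\leq r_0}|\Theta(u_r,h)|\to0$ as $h\to0$.
\end{lemma}

\begin{proof}
\emph{Square functions.} Put $v_r=r\partial_ru_r$ and $\nu=n+1$. Define
$$
e_r=r^\nu+|v_r|+\sum_{a=1}^\nu\bigl(r^a|\Na^au_r|\bigr)^{\nu/a},\qquad
E(r)^2=r^{-n}\int_M\sup_{B(y,r)}e_r^2\,dv(y).
$$
By the spectral theorem, the quantities $r^{b-m}\|u_r\|_{H^b}$ for $b>m$, and $r^{b-m}\|v_r\|_{H^b}$ for
$b\geq0$, tend to $0$ with $r$ and lie in $L^2((0,1),dr/r)$. For $p\geq2$ we have the Sobolev
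inequalities
$$
\int\sup_{B(y,r)}|f|^p\,dv(y)\leq C\sum_{i\leq n}r^{ip}\|\Na^if\|_{L^p}^p,\qquad
\|\Na^af\|_{L^p}\leq C\|f\|_{H^{a+m-n/p}} .
$$
We use them with $p=2$ for $v_r$, and with $p=2\nu/a$ for $\Na^au_r$, where $a-n/p>0$. They give
\begin{equation}
\label{E}
E\in L^2((0,1),dr/r),\qquad\|e_r\|_{L^\infty}\leq CE(r)\to0 .
\end{equation}
For $s\leq\ell$, let $e_{s,\ell}(x)=\sup_y(1+d(x,y)/\ell)^{-n}e_s(y)$. Its square is at most
$Cs^{-n}\int(1+d(x,y)/\ell)^{-2n}\sup_{B(y,s)}e_s^2\,dv(y)$. Integrating in $x$,
\begin{equation}
\label{max}
\|e_{s,\ell}\|_{L^2}\leq C\ell^mE(s).
\end{equation}

\emph{Tameness.} Choose $r_1$ with $e_r\leq1/(16k)$ for $r\leq r_1$. Then
\begin{equation}
\label{drift}
e^{2k|u_s-u_{s'}|}\leq(s'/s)^{1/8}\qquad(s\leq s'\leq r_1).
\end{equation}
Taking $s'=\min(r_1,s+d(x,y))$ and using $s'|\Na u_{s'}|\leq1$, we get
\begin{equation}
\label{growth}
e^{2k|u_s(y)-u_s(x)|}\leq C(1+d(x,y)/s)^{1/4}.
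\end{equation}
For $r\leq\ell$ we have $\|u_r-u_\ell\|_{L^2}\leq C\ell^m$ and $\|\Na(u_r-u_\ell)\|_{L^n}\leq C$. By
Trudinger's inequality, each power of $e^{|u_r-u_\ell|}$ has bounded averages on balls of radius $\ell$.
Consequently there is $K$ such that the functions
$$
e^{2k(u_r-u_r(x))}\quad(\ell\leq r\leq r_1),\qquad e^{2k(u_r-u_\ell(x))}\quad(r\leq\ell\leq r_1)
$$
are $K$-tame at scale $\ell$ about $x$. We take $K$ large enough to cover also the uniformly bounded
functions $e^{2kq}$ below. Let $L=\nu+n+1$ and $r_0=\min(r_1,\ell_0)$. Let $h_0\leq r_0\min e^{u_{r_0}}$
be small enough for Lemma~\ref{lemsoft}.

For $r\leq r_0$ and $h\leq h_0$, put $\Psi(x,r,h)=\psi(h^{2k}A(u_r))(x,x)$. For any $\ell$,
$$
\Psi=\ell^{-n}V(x)\,\cK_V,\qquad V=(\ell/h)^{2k}e^{2ku_r}.
$$
Let $\tau=he^{-u_r(x)}/r$. This is the ratio of the wavelength at $x$ to the smoothing scale.

\emph{The case $\tau\leq1$.} Take $\ell=\tau r$, so that $V=e^{2ku}$ with $u=u_r-u_r(x)$. Let
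$\varepsilon=\tau e_r(x)^{1/\nu}$. Then $\ell\leq\varepsilon\leq1$, and
$|\Na^au(x)|_{\tilde g}\leq\varepsilon^a$ for $1\leq a\leq\nu$. In $\tilde g$-normal coordinates $y$ at
$x$, let $q$ be the Taylor polynomial of $u$ of degree $n$, multiplied by $\chi(\varepsilon y)$. Here
$\chi$ is a fixed cutoff supported within the injectivity radius of $g$.

As a function of $\varepsilon y$, $q$ lies in a bounded subset of $C_c^\infty$. So the metrics
$e^{2q}\varepsilon^2\tilde g$ have uniformly bounded geometry, and \eqref{expand} gives
$|\cK_{e^{2kq}}|\leq C\varepsilon^{n+2}$ for small $\varepsilon$. For the remaining $\varepsilon$ the same
bound follows from Lemma~\ref{lemlocal}. Taylor's formula along minimizing geodesics gives, on all of
$M$,
$$
|u-q|(y)\leq C\jy^\nu\Bigl(\varepsilon^\nu+\sup_{d(x,z)\leq d(x,y)}|\Na^\nu u(z)|_{\tilde g}\Bigr)
\leq C\jy^{\nu+n}\tau^\nu e_{r,r}(x).
$$
By \eqref{growth} and Lemma~\ref{lemlocal}, $|\cK_V|\leq C\tau^\nu e_{r,r}(x)$. Thus
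\begin{equation}
\label{case1}
|\Psi|\leq Cr^{-n}\,\tau\,e_{r,r}(x).
\end{equation}

\emph{The case $\tau>1$.} Since $|v_\ell|<1/2$, there is a unique $\ell\in(r,r_0]$ with
$h=\ell e^{u_\ell(x)}$, and $dh/h\leq2\,d\ell/\ell$. Now $V=e^{2k(u_r-u_\ell(x))}$. We compare it with
$V'=e^{2k(u_\ell-u_\ell(x))}$, for which the first case gives $|\cK_{V'}|\leq Ce_{\ell,\ell}(x)$. By
\eqref{drift} and \eqref{growth}, we have $V(x)\leq(\ell/r)^{1/8}$ and
$$
|V-V'|(y)\leq C(\ell/r)^{1/8}\jy^{n+1}\int_r^\ell e_{s,\ell}(x)\,\frac{ds}s .
$$
By Lemma~\ref{lemlocal},
\begin{equation}
\label{case2}
|\Psi|\leq C\ell^{-n}(\ell/r)^{1/4}\Bigl(e_{\ell,\ell}(x)+\int_r^\ell e_{s,\ell}(x)\,\frac{ds}s\Bigr).
\end{equation}

\emph{Conclusion.} We integrate \eqref{case1} and \eqref{case2} first in $h$ and then in $x$. Using
\eqref{max} and $\|v_r\|_{L^2}\leq r^mE(r)$,
\begin{align*}
\int_M\int_0^{h_0}|v_r\Psi|\,\frac{dh}h\,dv
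&\leq CE(r)^2+CE(r)\int_r^{r_0}\Bigl(\frac r\ell\Bigr)^{m-\frac14}
\Bigl(E(\ell)+\int_r^\ell E(s)\frac{ds}s\Bigr)\frac{d\ell}\ell\\
&\leq CE(r)^2+CE(r)\int_r^{r_0}\frac rs\,E(s)\,\frac{ds}s .
\end{align*}
By \eqref{E} and Young's inequality, this is integrable against $dr/r$ on $(0,r_0)$. By \eqref{var},
$$
\sup_{r\leq r_0}|\Theta(u_r,h)|\leq|\Theta(u_{r_0},h)|
+\int_0^h\!\int_0^{r_0}\!\int_M|v_r(x)\Psi(x,r,s)|\,dv\,\frac{dr}r\,\frac{ds}s .
$$
Both terms tend to $0$ with $h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propstrong}]
Both $w_i$ and $u_r$ converge weakly to $w$. By Lemma~\ref{lemF}, $F(u_r)\to F(w)$. By isospectrality,
$\Theta(w_i,h)=\Theta(w_1,h)$. So for all small $h$, Lemma~\ref{lemsoft} shows that the limits below
exist and that
$$
F(w)-\lim_{i\to\infty}F(w_i)=\lim_{r\to0}\Theta(u_r,h)-\Theta(w_1,h).
$$
By Lemma~\ref{lemhard}, the right hand side tends to $0$ with $h$. Hence $F_k(w_i)\to F_k(w)$ for every
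$k\leq m$. Now \eqref{sumF} gives $\langle\cP w_i,w_i\rangle\to\langle\cP w,w\rangle$, and so
$\langle\cP(w_i-w),w_i-w\rangle\to0$. G\aa rding's inequality and Rellich's theorem give strong
convergence.
\end{proof}

\section{Compactness of isospectral sets}
\label{secproof}

\begin{lemma}
\label{lemboot}
A subset of $\cI$ which is precompact in $H^m$ is bounded in $C^\infty$.
\end{lemma}

\begin{proof}
Fix $j>m$. Put
$$
\omega=e^{(n-2j)w},\qquad\Sigma=\sum_{a=1}^j|\Na^aw|,\qquad\Omega=\sum_{a=1}^{j-1}|\Na^aw|^{2j/a}.
$$
The density $a_j(P^w_2)\,dv_w$ is $\omega\,dv$ times a polynomial in the $\Na^aw$, $a\geq1$, with at most
$2j$ derivatives in each monomial. Integration by parts brings its integral to the form
\begin{equation}
\label{heatj}
\int\omega\,\bigl(\sigma_j|\Na^jw|^2+p_j\bigr)\,dv .
\end{equation}
Each monomial of $p_j$ has at most $2j$ derivatives, no factor of order above $j$, and at most one factor
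of order $j$.

The constant $\sigma_j$ is read off from the terms quadratic in $w$ on a flat torus. By \cite{BGO}, the
terms of $\int a_j(\Delta-f)\,dv$ quadratic in the curvature and the function $f$ are
\begin{multline*}
\frac{(-1)^jj!}{2(4\pi)^m(2j+1)!}\int\Bigl((j^2-j-1)|\Na^{j-2}\Sc|^2+2|\Na^{j-2}\Rc|^2\\
+4(2j+1)(j-1)\langle\Na^{j-2}\Sc,\Na^{j-2}f\rangle+4(4j^2-1)|\Na^{j-2}f|^2\Bigr)dv .
\end{multline*}
Here $f=-\frac{n-2}{4(n-1)}\Sc$. To lowest order in $w$ we have $\Sc=2(n-1)\Delta w$ and
$\int|\Na^{j-2}\Rc|^2=\frac n{4(n-1)}\int|\Na^{j-2}\Sc|^2$. This gives
$$
\sigma_j=\frac{2(-1)^jj!}{(4\pi)^m(2j+1)!}\,(j-m)(j-m+1)\neq0 .
$$
Since \eqref{heatj} is constant on $\cI$, Young's inequality yields
\begin{equation}
\label{top}
\int\omega\,\Sigma^2\,dv\leq C+C\int\omega\,(1+\Omega)\,dv .
\end{equation}

By Trudinger's inequality on balls, $\int\omega^{\pm1}dv\leq C$, and the weights $\omega$ satisfy the
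$A_2$ condition uniformly. So the maximal operator $\cM$ is uniformly bounded on $L^2(\omega\,dv)$
\cite{Mu}. Let $\eta>0$. By precompactness there is $s_\eta$ such that
$\|\Na w\|_{L^n(B(x,s))}\leq\eta$ for all $s\leq s_\eta$, all $x$ and all $w$ in our set. Sobolev's
integral representation of $\Na w$ on $B(x,s)$ then gives
$$
|\Na^aw(x)|\leq C\eta s^{-a}+Cs^{j-a}\cM\Sigma(x)\qquad(1\leq a<j).
$$
With $s=\min\bigl(s_\eta,(\eta/\cM\Sigma(x))^{1/j}\bigr)$ this becomes
$|\Na^aw|^{j/a}\leq C\eta^{j/a-1}\cM\Sigma+C_\eta$. For small $\eta$ we can therefore absorb
$\int\omega\Omega\,dv$ in \eqref{top}, and we get $\int\omega\Sigma^2dv\leq C$. By the Cauchy--Schwarz
inequality, $\|\Na^jw\|_{L^1}\leq C$. Since $j>m$ was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
In case (i), $\cI$ is bounded in $H^m$ by Lemma~\ref{lemNC} and Proposition~\ref{propbound}. It is
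precompact in $H^m$ by Proposition~\ref{propstrong}, and so it is bounded in $C^\infty$ by
Lemma~\ref{lemboot}. It is closed because eigenvalues depend continuously on the metric. In case (ii),
every conformal metric has a M\"obius image whose volume has center of mass zero \cite{CY2}. The same
argument applies to these images.
\end{proof}

We finish with flat classes. If $g$ is flat, $P^w_{2k}=e^{-(m+k)w}\Delta^ke^{(m-k)w}$ is the {\sf GJMS}
operator of $g_w$ for every $k\geq1$. The quadratic invariant used below is analogous to one used by
Edward \cite{Ed} for the Neumann operator of a plane domain.

\begin{proposition}
\label{propflat}
In the conformal class of a closed connected flat manifold of even dimension $n\geq4$, the metrics for
which $P_2,P_4,\dots,P_{n+4}$ have prescribed spectra form a $C^\infty$-compact set.
\end{proposition}

\begin{proof}
Take $g$ flat and $\La=\log\Delta$, so that $A_k(w)=e^{k\La_w(k)}$ for all $k\geq1$. The function
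$R(\ga)=\Wres e^{\La_w(\ga)}$ is an even polynomial of degree at most $n+2$. Its values
$R(k)=\Wres A_k(w)^{1/k}$ for $1\leq k\leq m+2$ are fixed by the spectra. Hence so is $R(1/2)$. With
$u=e^{-w}$, formulas \eqref{defLw} and \eqref{mean} give
$$
R(1/2)=\Wres(u\Delta^{1/2}u\Delta^{1/2})=c\int_Mu\,\Delta^{m+1}u\,dv .
$$
Here $c$ is a positive multiple of $(-\frac12)_{m+1}(\frac12-m)_{m+1}$, so $c\neq0$. Thus the oscillation
of $u$ is bounded. The volume bounds $\min u$ from above. So $u$ is bounded and \eqref{NC} holds. We
conclude as in the proof of Theorem~\ref{thmC}(i).
\end{proof}

\begin{thebibliography}{GJMS}

\bibitem[Be]{Be} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger
inequality}, Ann. of Math. 138 (1993).

\bibitem[Br1]{Br1} T. Branson, \emph{Sharp inequalities, the functional determinant, and the
complementary series}, Trans. Amer. Math. Soc. 347 (1995).

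\bibitem[Br2]{Br2} T. Branson, \emph{An anomaly associated with 4-dimensional quantum gravity},
Comm. Math. Phys. 178 (1996).

\bibitem[BCY]{BCY} T. Branson, S.-Y. A. Chang, P. Yang, \emph{Estimates and extremals for zeta function
determinants on four-manifolds}, Comm. Math. Phys. 149 (1992).

\bibitem[BG\O]{BGO} T. Branson, P. Gilkey, B. \O rsted, \emph{Leading terms in the heat invariants},
Proc. Amer. Math. Soc. 109 (1990).

\bibitem[B\O]{BO} T. Branson, B. \O rsted, \emph{Explicit functional determinants in four dimensions},
Proc. Amer. Math. Soc. 113 (1991); \emph{Conformal geometry and global invariants},
Differential Geom. Appl. 1 (1991).

\bibitem[BPY]{BPY} R. Brooks, P. Perry, P. Yang, \emph{Isospectral sets of conformally equivalent
metrics}, Duke Math. J. 58 (1989).

\bibitem[CY1]{CY1} S.-Y. A. Chang, P. Yang, \emph{Isospectral conformal metrics on 3-manifolds},
J. Amer. Math. Soc. 3 (1990).

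\bibitem[CY2]{CY2} S.-Y. A. Chang, P. Yang, \emph{Extremal metrics of zeta function determinants on
4-manifolds}, Ann. of Math. 142 (1995).

\bibitem[Co]{Con} A. Connes, \emph{Quantized calculus and applications}, XIth International Congress of
Mathematical Physics (Paris, 1994), International Press, 1995.

\bibitem[Di]{Di} D. E. D\'\i az, \emph{Polyakov formulas for GJMS operators from AdS/CFT},
arXiv:0803.0571.

\bibitem[Do]{Do} J. S. Dowker, \emph{Determinants and conformal anomalies of GJMS operators on spheres},
arXiv:1010.0566.

\bibitem[Ed]{Ed} J. Edward, \emph{Pre-compactness of isospectral sets for the Neumann operator on planar
domains}, Comm. Partial Differential Equations 18 (1993).

\bibitem[FG]{FG} C. Fefferman, C. R. Graham, \emph{Juhl's formulae for GJMS operators and
$Q$-curvatures}, J. Amer. Math. Soc. 26 (2013).

\bibitem[GJMS]{GJMS} C. R. Graham, R. Jenne, L. Mason, G. Sparling, \emph{Conformally invariant powers of
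the Laplacian, I: Existence}, J. London Math. Soc. 46 (1992).

\bibitem[GZ]{GZ} C. R. Graham, M. Zworski, \emph{Scattering matrix in conformal geometry},
Invent. Math. 152 (2003).

\bibitem[Gu]{Gu} M. Gursky, \emph{Compactness of conformal metrics with integral bounds on curvature},
Duke Math. J. 72 (1993).

\bibitem[KV]{KV} M. Kontsevich, S. Vishik, \emph{Geometry of determinants of elliptic operators},
arXiv:hep-th/9406140.

\bibitem[LP]{LP} J. Lee, T. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987).

\bibitem[LW]{LW} X. Liu, Z. Wang, \emph{On isospectral compactness in conformal class for 4-manifolds},
arXiv:1606.02070.

\bibitem[Lu]{Lu} M. Ludewig, \emph{Asymptotic expansions and conformal covariance of the mass of
conformal differential operators}, Ann. Global Anal. Geom. 52 (2017).

\bibitem[Mu]{Mu} B. Muckenhoupt, \emph{Weighted norm inequalities for the Hardy maximal function},
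Trans. Amer. Math. Soc. 165 (1972).

\bibitem[Ok]{Ok} K. Okikiolu, \emph{The Campbell--Hausdorff theorem for elliptic operators and a related
trace formula}, Duke Math. J. 79 (1995).

\bibitem[OPS]{OPS} B. Osgood, R. Phillips, P. Sarnak, \emph{Extremals of determinants of Laplacians} and
\emph{Compact isospectral sets of surfaces}, J. Funct. Anal. 80 (1988).

\bibitem[Pol]{Pol} A. Polyakov, \emph{Quantum geometry of bosonic strings}, Phys. Lett. B 103 (1981).

\bibitem[Pon]{Po} R. Ponge, \emph{The logarithmic singularities of the Green functions of the conformal
powers of the Laplacian}, Contemp. Math. 630 (2014).

\bibitem[SY]{SY} R. Schoen, S.-T. Yau, \emph{Conformally flat manifolds, Kleinian groups and scalar
curvature}, Invent. Math. 92 (1988).

\bibitem[Sc]{Sc} S. Scott, \emph{The residue determinant}, Comm. Partial Differential Equations 30 (2005).

\bibitem[Ug]{Ug} W. J. Ugalde, \emph{A construction of critical GJMS operators using Wodzicki's residue},
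Comm. Math. Phys. 261 (2006).

\bibitem[WX]{WX} J. Wei, X. Xu, \emph{On conformal deformations of metrics on $S^n$},
J. Funct. Anal. 157 (1998).

\bibitem[Wo]{Wo} M. Wodzicki, \emph{Local invariants of spectral asymmetry}, Invent. Math. 75 (1984).

\bibitem[Xu]{Xu} K. Xu, \emph{Compactness of isospectral conformal metrics on 4-manifolds},
arXiv:1911.13100.

\end{thebibliography}

\end{document}
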